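\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin = 3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\rk}{rk}

\title{On Hirzebruch-type inequalities of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an infinite sequence of inequalities for the weak combinatorics of complex line arrangements, starting with Langer's form of Hirzebruch's inequality. As a corollary, $d$ complex lines and $t$ points have at most $2(dt)^{2/3}+\max\{d,t\}$ incidences, which improves the Szemer\'edi--Trotter theorem even over the reals. The proof uses a Hermitian substitute for polynomial partitioning. It also gives complex versions of the Guth--Katz and Pach--Sharir theorems with no loss in the exponents, and a bound on rich lines conjectured by Dvir and Gopi.
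\end{abstract}

\maketitle

Which numbers $t_m$ of points of multiplicity $m$ can occur in an arrangement of $d$ lines in $\CP^2$? Hirzebruch's inequality~\cite{Hirzebruch} forces a non-trivial arrangement to have double or triple points, and Langer~\cite{Langer} sharpened it to
\begin{equation}\label{e:Langer}
t_2+\frac34 t_3 \ge d+\sum_{m\ge5}\frac{m(m-4)}4\,t_m,
\end{equation}
provided that no multiplicity exceeds $2d/3$. Topology gives further restrictions, such as Golla's congruence for arrangements with odd multiplicities~\cite{Golla}. These results allow a fixed proportion of all pairs of lines to meet at points of very high multiplicity. The Szemer\'edi--Trotter theorem rules this out unless those points are few, but its classical proofs have little in common with that of~\eqref{e:Langer}. We show that the two statements come from a single family of inequalities.

\begin{thm}\label{t:main}
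The number of incidences between $d$ lines and $t$ points in $\CP^2$ is at most
\[
2(dt)^{2/3}+\max\{d,t\}.
\]
\end{thm}

Here an \emph{incidence} is a pair formed by one of the points and one of the lines through it. Integer grids show that the exponent is optimal.

For real lines, a bound of this shape is due to Szemer\'edi and Trotter~\cite{ST}, and the best constant known to us is Ackerman's $2.44$~\cite{Ackerman}. The complex case was proved by T\'oth~\cite{Toth}, with constant $10^{60}$, and by Zahl~\cite{ZahlST}. We also recall a recent preprint of Lewko that obtains the constant $3$ by the polynomial method; we quote it from memory and do not use it.

An \emph{$(n_k)$-configuration} consists of $n$ lines and $n$ points, with $k$ of the points on each line and $k$ of the lines through each point.

\begin{cor}
If an $(n_k)$-configuration is realised by complex lines, then $n\ge (k-1)^3/8$.\hfill $\qed$
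\end{cor}

For comparison, Aceto and Golla~\cite{AG} prove that $n\ge k^2-5$ for locally-flat realisations; see~\cite{AMP} for the smooth case.

We deduce Theorem~\ref{t:main} from the following statement, in which $m_p$ denotes the multiplicity of a singular point $p$.

\begin{thm}\label{t:orders}
Let $L$ be a complex line arrangement of degree $d$, and let $r$ be a positive integer with $r(r+1)\le 2d$. There is a set $\mathcal E$ of at most $r-1$ singular points of $L$, each of multiplicity greater than $\frac{4d}{r(r+1)}$, such that
\[
\sum_{p\notin\mathcal E,\ m_p>r} m_p(m_p-r)\le \frac{2d^2}{r+1}-rd.
\]
In particular, if $t_m=0$ for all $m>\frac{4d}{r(r+1)}$, then
\[
\sum_{m>r}m(m-r)\,t_m\le \frac{2d^2}{r+1}-rd.
\]
\end{thm}

For $r=1$ equality holds, and we get the count of pairs $\sum m(m-1)t_m=d(d-1)$. Using this count, the case $r=2$ becomes~\eqref{e:Langer}, with the same hypothesis. The case $r=3$ reads
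\[
t_2+3t_3+2t_4\ge \frac{5d}2+\sum_{m\ge6}\frac{m(m-5)}2\,t_m
\]
when no multiplicity exceeds $d/3$. The Hesse arrangement, with $d=t_2=12$ and $t_4=9$, attains equality for both $r=2$ and $r=3$.

Over the reals, many incidence bounds are proved by cutting space into cells with a polynomial~\cite{GK}. A complex hypersurface does not separate, and complex versions of these bounds have typically lost an $\varepsilon$ in the exponent. Proposition~\ref{p:kernel} below replaces the cells, and removes this loss in the next three theorems.

\begin{thm}\label{t:rich}
For each $N\ge2$ there is a constant $C$ with the following property. Let $P$ be a set of $n$ points in $\C^N$, let $k\ge2$ and $\alpha\ge C$, and suppose that at least $\alpha n^2/k^{N+1}$ lines each contain $k$ or more points of $P$. Then some hyperplane contains at least $\alpha n/(16k^{N-1})$ points of $P$.
\end{thm}

Dvir and Gopi~\cite{DG} proved such a statement with $n^2/k^N$ in the hypothesis, and conjectured that $N+1$ is the correct exponent. Hablicsek and Scherr~\cite{HS} confirmed this over $\mathbb R$, and Zahl~\cite{ZahlRich} did so over $\C$ up to a factor $n^\varepsilon$. (The conjecture has a finer form, involving subspaces of all dimensions, which we do not address.)

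\begin{thm}\label{t:space}
Consider $t$ points and $d$ lines in $\C^3$, with at most $\sqrt d$ of the lines in any plane. The number of incidences is $O(t^{1/2}d^{3/4}+t+d)$.
\end{thm}

The real case is due to Guth and Katz~\cite{GK}. Over $\C$, Koll\'ar~\cite{Kollar} covers the range $t\ge d^{3/2}$, and Sheffer and Zahl~\cite{SZ} bound the number of multiple points up to a factor $d^\varepsilon$.

\begin{thm}\label{t:curves}
Consider $t$ points and $d$ irreducible curves of degree at most $\delta$ in $\CP^2$. Suppose that, for some $k\ge2$, any $k$ of the points lie on at most $s$ of the curves. The number of incidences is
\[
O\big(t^{\frac k{2k-1}}d^{\frac{2k-2}{2k-1}}+t+d\big),
\]
where the constant depends only on $\delta$, $k$, and $s$.
\end{thm}

The real case is due to Pach and Sharir~\cite{PS}. Sheffer, Szab\'o, and Zahl~\cite{SSZ} proved the complex case up to a factor $t^\varepsilon$. We have not been able to compare the last three theorems with what Lewko's method yields.

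Two ideas come from earlier work. Dvir and Gopi~\cite{DG} use the Veronese embedding to turn collinear points into linearly dependent vectors. Rescaling vectors to a tight frame goes back to Barthe~\cite{Barthe} and Forster~\cite{Forster}. Scaling arguments were applied to Sylvester--Gallai problems in~\cite{DSW}, and de Borbon and Panov~\cite{dBP} use tight frames to study Hirzebruch's quadratic form. What we add is to apply the frame inequality to the Veronese vectors themselves, after dividing out the span of their densest part.

\subsection*{Notation and background} Fix $N\ge2$ and $e\ge0$, and let $R=\binom{e+N}N$ be the dimension of the space of forms of degree $e$ on $\CP^N$. Evaluation at a point $p$ is a linear functional $v_p$ on this space, defined up to scale. For a finite set $S\subset\CP^N$, let $\rk S$ be the dimension of the span of the $v_p$ with $p\in S$. We use the following standard facts.
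\begin{itemize}
\item $\rk S<R$ if and only if a non-zero form of degree $e$ vanishes on $S$.
\item $\rk(S\cup T)-\rk T\le\rk(S\cup T')-\rk T'$ whenever $T'\subset T$.
\item If $S$ is collinear, then $\rk S=\min\{|S|,e+1\}$. If $S$ lies on an irreducible plane curve of degree $\delta$, then $\rk S\le\delta e+1$, by B\'ezout's theorem.
\end{itemize}
We write $x_+=\max\{x,0\}$. By a \emph{kernel} on a finite set $Q$ we mean a symmetric function $K\colon Q\times Q\to[0,1]$ with $K(p,p)=1$ for all $p$.

\vskip 0.3cm

The first lemma is a version of the theorem of Barthe and Forster. We include its proof.

\begin{lemma}\label{l:frame}
Let $(v_p)_{p\in Q}$ be a finite family of vectors in a complex vector space. For $S\subset Q$, write $\dim S$ for the dimension of the span of $(v_p)_{p\in S}$. Suppose that $|S|\le\lambda\dim S$ for all $S\subset Q$. Then there is a kernel $K$ on $Q$ such that
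\[
\sum_{q\in Q}K(p,q)\le\lambda
\qquad\text{and}\qquad
\sum_{p,q\in S}K(p,q)\ge\frac{|S|^2}{\dim S}
\]
for all $p\in Q$ and all non-empty $S\subset Q$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is non-empty and that the vectors span $\C^D$. For $w\in[0,\infty)^Q$, the matrix $A(w)=\sum_p\exp(w_p)\,v_pv_p^*$ is positive definite. By the Cauchy--Binet formula,
\[
\det A(w)=\sum_B|\det(v_p)_{p\in B}|^2\exp\Big(\sum_{p\in B}w_p\Big),
\]
where $B\subset Q$ runs over the bases. Choose a basis $B$ greedily, in order of decreasing $w_p$. Then
\[
\sum_{p\in B}w_p=\int_0^\infty\dim\{p: w_p>\tau\}\,d\tau\ge\frac1\lambda\sum_{p\in Q}w_p.
\]
It follows that, for each $\mu>\lambda$, the function $\log\det A(w)-\mu^{-1}\sum_pw_p$ tends to $+\infty$ as $w\to\infty$ in $[0,\infty)^Q$. Let $w$ be a minimum point, and set
\[
x_p=\exp(w_p/2)\,A(w)^{-1/2}v_p,
\]
so that $\sum_px_px_p^*$ is the identity. The partial derivatives of our function at $w$ are non-negative, and they equal $|x_p|^2-\mu^{-1}$. Hence $|x_p|^2\ge\mu^{-1}$ for all $p$.

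Let $u_p=x_p/|x_p|$ and $K_\mu(p,q)=|\langle u_p,u_q\rangle|^2$. This is a kernel, and
\[
\sum_qK_\mu(p,q)\le\mu\sum_q|\langle u_p,x_q\rangle|^2=\mu.
\]
The Gram matrix of $(u_p)_{p\in S}$ is Hermitian, with trace $|S|$ and rank $\dim S$. The sum of the squares of its eigenvalues is $\sum_{p,q\in S}K_\mu(p,q)$, and by the Cauchy--Schwarz inequality this is at least $|S|^2/\dim S$. Finally, let $K$ be a limit point of the kernels $K_\mu$ as $\mu\to\lambda$.
\end{proof}

\begin{prop}\label{p:kernel}
Let $P\subset\CP^N$ be finite and non-empty, let $e\ge0$, and put $\lambda=|P|/R$. Among the subsets $S\subset P$ that maximise $|S|-\lambda\rk S$, let $P_0$ have the fewest points, and put $P'=P\setminus P_0$. Then $P_0$ is contained in the zero set $\Gamma$ of a non-zero form of degree $e$. Moreover, there is a kernel $K$ on $P'$ such that, for all $p\in P'$ and all non-empty $S\subset P'$,
\begin{align}
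\sum_{q\in P'}K(p,q)&\le\lambda,\label{e:upper}\\
\sum_{p,q\in S}K(p,q)&\ge\frac{|S|^2}{\rk(S\cup P_0)-\rk P_0}\ge\frac{|S|^2}{\rk S}.\label{e:lower}
\end{align}
\end{prop}

\begin{proof}
If $\rk P_0=R$, then $|P_0|-\lambda\rk P_0\le0$, so the empty set is a smaller maximiser. Therefore $\rk P_0<R$, which gives $\Gamma$.

For $S\subset P'$, comparing $S\cup P_0$ with $P_0$ gives
\[
|S|\le\lambda\big(\rk(S\cup P_0)-\rk P_0\big).
\]
So Lemma~\ref{l:frame} applies to the images of the vectors $v_p$, $p\in P'$, in the quotient by the span of the $v_p$, $p\in P_0$.
\end{proof}

One should think of $K(p,\cdot)$ as the indicator function of the cell containing $p$. By~\eqref{e:upper} each cell has at most $\lambda$ points, and by~\eqref{e:lower} a line behaves as if it met at most $e+1$ cells.

For a line $\ell$, let $E(\ell)$ be the sum of $K(p,q)$ over all ordered pairs of distinct points $p,q\in\ell\cap P'$. Two points lie on only one line, so~\eqref{e:upper} gives
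\begin{equation}\label{e:total}
\sum_\ell E(\ell)\le|P|\,(\lambda-1)_+.
\end{equation}
If $\ell$ contains $m$ points of $P\setminus\Gamma\subset P'$, then~\eqref{e:lower} gives
\begin{equation}\label{e:line}
E(\ell)\ge\frac{m\,(m-e-1)_+}{e+1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:orders}]
Let $P$ be the set of $d$ points dual to the lines of $L$. A singular point of $L$ of multiplicity $m$ corresponds to a line containing exactly $m$ points of $P$. Apply Proposition~\ref{p:kernel} with $N=2$ and $e=r-1$, so that
\[
\lambda=\frac{2d}{r(r+1)}\ge1.
\]
Call a line \emph{exceptional} if it contains at least $r$ points of $P_0$. Such a line is a component of $\Gamma$, so there are at most $r-1$ of them. Let $\mathcal E$ be the corresponding set of singular points of $L$.

We first check that an exceptional line $\ell$ contains more than $2\lambda$ points of $P$. Let $V\ne0$ be the space of forms of degree $r-1$ vanishing on $P_0$. They are all divisible by an equation of $\ell$, and the quotients form a space $V'$ of forms of degree $r-2$ vanishing on $P_0\setminus\ell$. In homogeneous coordinates $x,y,z$, the space $xV'+yV'+zV'$ also vanishes on $P_0\setminus\ell$, and it has dimension at least $\dim V+2$. Indeed, use the lexicographic order with $x>y>z$, and let $M$ be the smallest leading monomial in $V'$. Then $yM$ and $zM$ are smaller than all leading monomials in $xV'$. Therefore $\rk(P_0\setminus\ell)\le\rk P_0-2$. Since $P_0\setminus\ell$ is smaller than $P_0$, it is not a maximiser, and so $|\ell\cap P_0|>2\lambda$.

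Now let $\ell$ be a non-exceptional line containing $m>r$ points of $P$, of which $a<r$ are in $P_0$. The set $S=\ell\cap P'$ has $m-a$ points, and
\[
\rk(S\cup P_0)-\rk P_0\le\rk(\ell\cap P)-\rk(\ell\cap P_0)=r-a.
\]
By~\eqref{e:lower},
\[
E(\ell)\ge\frac{(m-a)^2}{r-a}-(m-a)=\frac{m-a}{r-a}\,(m-r)\ge\frac{m(m-r)}r.
\]
Summing over these lines and using~\eqref{e:total}, we get
\[
\sum_{p\notin\mathcal E,\ m_p>r}m_p(m_p-r)\le rd(\lambda-1)=\frac{2d^2}{r+1}-rd.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By duality we may assume that $1\le d\le t$. Let $m_1,\dots,m_t$ be the numbers of lines through the points, and $I=\sum m_i$. If $t>d^2$, then
\[
I\le t+\sum\binom{m_i}2\le t+\binom d2\le t+(dt)^{2/3}.
\]
Otherwise, put $X=(d^2/t)^{1/3}$ and $r=\lfloor X\rfloor$. Since $1\le X\le d^{1/3}$, we have $r\ge1$ and $r(r+1)\le2d$, so Theorem~\ref{t:orders} applies.

Suppose that $j\le r-1$ of our points belong to $\mathcal E$. Each pair of them lies on at most one line, so together they account for at most $d+\binom j2\le d+jr$ incidences. Set $m_i'=r$ for these points and $m_i'=m_i$ for the others. Then
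\[
I\le d+\sum m_i'.
\]
The function $\varphi(x)=x(x-r)_+$ is convex and non-decreasing on $[0,\infty)$. By Theorem~\ref{t:orders}, and because $r\le X<r+1$,
\[
\frac1t\sum\varphi(m_i')\le\frac{2X^3}{r+1}<2X^2\le2X(2X-r)=\varphi(2X).
\]
By Jensen's inequality the mean of the $m_i'$ is less than $2X$. Hence $I\le d+2Xt=d+2(dt)^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rich}]
Let $\mathcal L$ be the set of lines containing at least $k$ points of $P$. Since $|\mathcal L|\le n^2$, we have $\alpha\le k^{N+1}$. By taking $C$ large, we may therefore assume that $k\ge16$.

Apply Proposition~\ref{p:kernel} with $e=\lfloor k/8\rfloor$, so that $\lambda\le N!\,8^Nn/k^N$. A line of $\mathcal L$ that is not contained in $\Gamma$ has at least $k-e\ge2(e+1)$ points of $P\setminus\Gamma$. For such a line $E(\ell)\ge k/2$, by~\eqref{e:line}. By~\eqref{e:total} there are at most $2N!\,8^Nn^2/k^{N+1}$ such lines. If $C$ is large, it follows that the set $\mathcal L_0$ of lines of $\mathcal L$ contained in $\Gamma$ satisfies $|\mathcal L_0|\ge|\mathcal L|/2$.

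We conclude with the usual minimal-degree argument, as in~\cite{DG,HS}. Starting from $P$ and $\mathcal L_0$, repeatedly delete any line with fewer than $k/4$ remaining points, and any point on fewer than $k|\mathcal L_0|/(4n)$ remaining lines. This removes at most $k|\mathcal L_0|/2$ of the at least $k|\mathcal L_0|$ incidences, so some lines remain.

Let $f$ be a non-zero polynomial of least degree that vanishes on all remaining lines. Then $1\le\deg f\le e<k/4$. By minimality, some partial derivative of $f$ does not vanish identically on some remaining line. As its degree is less than $k/4$, it is non-zero at some remaining point $p$. All remaining lines through $p$ lie in the tangent hyperplane to $\{f=0\}$ at $p$. The number of points of $P$ in this hyperplane is thus at least
\[
\frac{k|\mathcal L_0|}{4n}\,(k-1)\ge\frac{k^2|\mathcal L|}{16n}\ge\frac{\alpha n}{16k^{N-1}}.\qedhere
\]
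\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:space}]
We use the following theorem of Koll\'ar~\cite{Kollar}: if no plane contains more than $\sqrt n$ out of $n$ lines in $\C^3$, then these lines have $O(nt^{1/3}+t)$ incidences with any $t$ points. This settles the case $t\ge d^{3/2}$. If $t\le\sqrt d$, the number of incidences is at most $d+\binom t2=O(d)$.

In the remaining range, let $e=\lceil t^{1/2}d^{-1/4}\rceil$. Then $e\le2t^{1/2}d^{-1/4}\le2\sqrt d$, and it suffices to prove the bound $O(de)$. Note that the four quantities
\[
t,\qquad t\sqrt d/e,\qquad t^{2/3}d^{1/2},\qquad e^2t^{1/3}
\]
are all $O(de)$. Apply Proposition~\ref{p:kernel} to the given points, so that $\lambda\le6t/(e+1)^3$.

Let $m_\ell$ be the number of points on $\ell$ that are not on $\Gamma$. By~\eqref{e:total} and~\eqref{e:line},
\[
\sum_\ell(m_\ell-e-1)_+^2\le(e+1)t\lambda\le6t^2/e^2.
\]
By the Cauchy--Schwarz inequality, $\sum m_\ell\le d(e+1)+t\sqrt{6d}/e=O(de)$. A line not contained in $\Gamma$ meets it in at most $e$ points. So it remains to count incidences with the lines contained in $\Gamma$. For these we use the flat-point argument of~\cite{GK,EKS}.

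The surface $\Gamma$ is a union of at most $e$ planes and of a surface $\{F=0\}$, where $F$ is reduced and has no linear factor. Suppose that $F$ is not constant, and consider the polynomials
\[
\operatorname{Hess}F\,(\nabla F\times a,\nabla F\times b),
\]
where $a$ and $b$ run over the coordinate vectors. They have degree at most $3e$, and they vanish at the singular points of $\{F=0\}$. At a smooth point, they all vanish exactly when the second fundamental form does. This happens whenever three lines of the surface pass through the point. It does not happen identically on any component, since no component is a plane.

A general linear combination $G$ of these polynomials is therefore coprime to $F$, and vanishes at every point that lies on three lines of $\{F=0\}$. By B\'ezout's theorem, at most $3e^2$ lines lie in $\{F=G=0\}$. Each of the other lines in $\{F=0\}$ has at most $3e$ points where $G=0$, and each point where $G\ne0$ lies on at most two of them. So those other lines contribute at most $3de+2t$ incidences.

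From the given lines in $\{F=G=0\}$, repeatedly remove all those in any plane that contains more than $e$ of the ones left. This uses at most $3e$ planes, and leaves at most $3e^2$ lines with at most $e$ in any plane. Add general lines until there are $3e^2$. By Koll\'ar's theorem, these contribute $O(e^2t^{1/3}+t)$ incidences.

All lines not yet counted lie in a list of at most $4e$ planes. Assign each of these lines, and each point in their union, to the first plane of the list that contains it. If $p\in\ell$ and the two are assigned to different planes, then the plane of $p$ comes earlier and does not contain $\ell$. This accounts for at most $4e$ incidences on each line. Finally, suppose that $t_i$ points and $d_i\le\sqrt d$ lines are assigned to the $i$-th plane. By Theorem~\ref{t:main} and H\"older's inequality, the incidences within the planes number at most
\[
\sum_i\big(2(t_id_i)^{2/3}+t_i+d_i\big)\le2t^{2/3}\Big(\sum_id_i^2\Big)^{1/3}+t+d\le2t^{2/3}d^{1/2}+t+d,
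\]
which is $O(de)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curves}]
A curve through $m$ of the points satisfies $m\le k-1+\binom mk$. Hence there are at most $(k-1)d+st^k$ incidences, which settles the case $d\ge t^k$.

Otherwise, let $e=\lceil(t^k/d)^{1/(2k-1)}\rceil$. It suffices to prove the bound $O(de+t)$. Apply Proposition~\ref{p:kernel} to the given points, so that $\lambda\le2t/e^2$. Each curve meets the union of the components of $\Gamma$ other than itself in at most $\delta e$ points. Each point of $\Gamma$ has at most one incidence not counted in this way. So the points on $\Gamma$ contribute at most $\delta de+t$ incidences.

For one of the curves $\gamma$, let $S_\gamma$ be the set of given points on $\gamma\setminus\Gamma$, and $m_\gamma=|S_\gamma|$. For $p\in S_\gamma$, put
\[
x(p,\gamma)=\sum_{q\in S_\gamma\setminus\{p\}}K(p,q).
\]
Sum the product $K(p,q_1)\cdots K(p,q_{k-1})$ over all ordered tuples of distinct points of $S_\gamma\setminus\{p\}$. Since $K\le1$, the result is at least $(x(p,\gamma)-k+2)_+^{k-1}$. Each tuple lies, together with $p$, on at most $s$ curves. Therefore~\eqref{e:upper} gives
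\[
\sum_\gamma\sum_{p\in S_\gamma}\big(x(p,\gamma)-k+2\big)_+^{k-1}\le st\lambda^{k-1}.
\]

Let $\rho=\delta e+1$. The curves with $m_\gamma<2k\rho$ contribute $O(de)$ incidences. For each of the others, \eqref{e:lower} shows that the mean of $x(p,\gamma)-k+2$ over $S_\gamma$ is at least $m_\gamma/\rho-k+1\ge m_\gamma/(2\rho)$. Summing over these curves and using Jensen's inequality, we get
\[
\sum m_\gamma^k\le st\,(2\rho\lambda)^{k-1}=O(t^k/e^{k-1})=O(de^k).
\]
By H\"older's inequality, $\sum m_\gamma=O(de)$.
\end{proof}

\begin{remark}
A finite configuration over a field of characteristic zero can be realised over $\C$, so Theorems~\ref{t:main} and~\ref{t:orders} hold over all such fields. We do not claim that the constant $2$ is optimal. Our argument relies on the linear structure of the space of forms, and it does not apply to the locally-flat arrangements of~\cite{Golla,AG}. We do not know whether the inequalities with $r\ge3$ hold for symplectic line arrangements.
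\end{remark}

{\small
\begin{thebibliography}{AMP26}

\bibitem[Ack19]{Ackerman} E.~Ackerman, \emph{On topological graphs with at most four crossings per edge}, Comput. Geom. \textbf{85} (2019).

\bibitem[AG26]{AG} P.~Aceto and M.~Golla, \emph{Topological line arrangements with high multiplicities}, arXiv:2607.09398.

\bibitem[AMP26]{AMP} P.~Aceto, D.~McCoy, and J.~Park, \emph{Smooth realizations of line configurations}, arXiv:2607.09439.

\bibitem[Bar98]{Barthe} F.~Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. \textbf{134} (1998).

\bibitem[dBP26]{dBP} M.~de Borbon and D.~Panov, \emph{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, arXiv:2601.15430.

\bibitem[DG15]{DG} Z.~Dvir and S.~Gopi, \emph{On the number of rich lines in truly high dimensional sets}, 31st Symposium on Computational Geometry, 2015.

\bibitem[DSW14]{DSW} Z.~Dvir, S.~Saraf, and A.~Wigderson, \emph{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma \textbf{2} (2014).

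\bibitem[EKS11]{EKS} Gy.~Elekes, H.~Kaplan, and M.~Sharir, \emph{On lines, joints, and incidences in three dimensions}, J. Combin. Theory Ser. A \textbf{118} (2011).

\bibitem[For02]{Forster} J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. \textbf{65} (2002).

\bibitem[GK15]{GK} L.~Guth and N.~H.~Katz, \emph{On the Erd\H os distinct distances problem in the plane}, Ann. of Math. \textbf{181} (2015).

\bibitem[Gol24]{Golla} M.~Golla, \emph{On line arrangements with odd multiplicities}, arXiv:2403.17260.

\bibitem[Hir83]{Hirzebruch} F.~Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem[HS16]{HS} M.~Hablicsek and Z.~Scherr, \emph{On the number of rich lines in high dimensional real vector spaces}, Discrete Comput. Geom. \textbf{55} (2016).

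\bibitem[Kol15]{Kollar} J.~Koll\'ar, \emph{Szemer\'edi--Trotter-type theorems in dimension $3$}, Adv. Math. \textbf{271} (2015).

\bibitem[Lan03]{Langer} A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. \textbf{86} (2003).

\bibitem[PS98]{PS} J.~Pach and M.~Sharir, \emph{On the number of incidences between points and curves}, Combin. Probab. Comput. \textbf{7} (1998).

\bibitem[SSZ18]{SSZ} A.~Sheffer, E.~Szab\'o, and J.~Zahl, \emph{Point-curve incidences in the complex plane}, Combinatorica \textbf{38} (2018).

\bibitem[ST83]{ST} E.~Szemer\'edi and W.~T.~Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica \textbf{3} (1983).

\bibitem[SZ21]{SZ} A.~Sheffer and J.~Zahl, \emph{Distinct distances in the complex plane}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem[T\'ot15]{Toth} Cs.~D.~T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica \textbf{35} (2015).

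\bibitem[Zah15]{ZahlST} J.~Zahl, \emph{A Szemer\'edi--Trotter type theorem in $\mathbb R^4$}, Discrete Comput. Geom. \textbf{54} (2015).

\bibitem[Zah16]{ZahlRich} J.~Zahl, \emph{A note on rich lines in truly high dimensional sets}, Forum Math. Sigma \textbf{4} (2016).

\end{thebibliography}
}

\end{document}
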